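# The Price of a Visible State: Lower Bounds on the Amortized Expected Cost of Dictionaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bound proved with potentials or credits holds even when the client chooses each operation after inspecting the data structure. We show that dictionaries in general admit no constant bound of this kind. For $n$ operations, polynomial space, and keys and words of $\log^2 n$ bits, every dictionary needs $\Omega(\log\log n/\log\log\log n)$ amortized expected memory accesses against such a client. The bound holds in the unrestricted cell-probe model, and both insertions and lookups may use unlimited fresh randomness. For each superlinear polynomial space bound, we determine exactly which word sizes permit constant cost. A second theorem rules out deterministic constant-time dictionaries in linear space already for keys of $(1+\theta)\log n$ bits. As a consequence, no word-based dictionary has a constant-credit specification in the expected-cost logic Tachis that is valid for all word sizes.

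## 1 Introduction

The potential method [20] bounds the cost of a data structure one operation at a time. Tachis [1] brings this method to randomized higher-order programs. There, a representation invariant stores credits, and each operation must restore the invariant while staying within its budget in expectation.

Hash tables are an awkward case. The hash map specifications in [1] cover keys that have not been hashed before, and the case of previously hashed keys is left open. What a client would like is a fixed price for every insertion and every lookup, whatever the key.

The textbook analysis does not supply this. It assumes that the keys are chosen independently of the hash function [3, 4], whereas a specification of a single operation applies to every key in every state satisfying the invariant. With chaining, for example, a client that sees the table can keep asking for the last key of the longest bucket. One might hope to repair the table by rehashing, self-adjustment or randomized lookups.

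We prove that no repair achieves constant cost. The question contains an old problem in data structures: whether hashing can be replaced by a deterministic dictionary with constant time per operation. The published lower bounds that we know of restrict the form of the dictionary [4, 5]. An unpublished manuscript of Sundar, reported in [6], claims a cell-probe bound for deterministic dictionaries of the same order as ours. Randomized lookups raise a further difficulty, because a lookup can hide its first probe even from a client that knows the entire memory [9].

**Contributions.** We establish:

- A cell-probe lower bound of $\Omega(\log\log n/\log\log\log n)$ for arbitrary randomized dictionaries against clients that see the memory. Lookups may also reorganize the structure.
- A characterization of the word sizes for which constant cost is possible in space $n^a$, for each $a>1$.
- A superconstant lower bound in the usual setting of linear space and $\Theta(\log n)$-bit words, when lookups are deterministic.
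- A lower bound on the credits in any per-operation Tachis specification of a word-based dictionary.

**Outline.** Section 2 describes the argument informally, and Section 3 fixes the model. Section 4 states the lower bounds, and Section 5 applies them. Section 6 contains the proofs. Section 7 discusses related and future work, and Section 8 concludes.

## 2 Key Ideas

We remove the probes of a lookup one at a time, and in exchange give the lookup a string of *advice* about the current memory. The advice stays much shorter than the number of keys that may still be inserted. When no probes remain, the advice alone would have to answer membership queries, which is impossible.

### 2.1 Probes That Stay Put

Suppose the first probe for $x$ goes to a cell $h(x)$, where $h$ rarely changes. We restrict future keys to a few buckets of $h$ and put the corresponding cells in the advice. The buckets are sampled at random, and there are more of them than there are bits of old advice. The old advice therefore cannot distinguish the restricted keys from typical ones.

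### 2.2 Probes That Move

Suppose instead that a few further insertions can change $h$. We describe several such short continuations in the advice, and answer a lookup in a random one of them. The first probe is then spread over so many cells that it is unlikely to meet a recently changed cell. We skip the probe and guess that the cell still has its old content.

A general dictionary mixes these behaviours at many time scales. A minimax argument finds a scale at which the two treatments together cover almost all of the probability.

### 2.3 Accounting for Wrong Guesses

A later restriction of the keys could concentrate on precisely those for which an earlier guess is wrong. We therefore record the distribution of all skipped probes and maintain two bounds on it. It puts little mass on any set of cells that the insertions can afford to change. It also puts little mass on small sets of cells, even when different groups of keys use different sets. Together, these bounds survive random restriction with only additive losses.

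## 3 Preliminaries

Logarithms are binary.

### 3.1 Probabilities

We use the minimax theorem for finite zero-sum games and the following standard inequalities.

- **Bounded differences.** Suppose a function $f$ of $N$ independent variables changes by at most $\sigma/N$ when one variable changes. Then $\Pr[f>\mathbb Ef+\varepsilon]\le\exp(-2\varepsilon^2N/\sigma^2)$. This includes Hoeffding's inequality for averages.
- **Chernoff bounds.** For a sum $S$ of independent variables in $[0,1]$, we have $\Pr[S\le \mathbb ES/2]\le\exp(-\mathbb ES/8)$, and $\Pr[S\ge z]\le2^{-z}$ whenever $z\ge6\,\mathbb ES$.

### 3.2 Dictionaries and Their Cost

We use Yao's cell-probe model [2]. A memory consists of $s$ cells of $w\ge2$ bits, where $n\le s\le2^w$. Keys come from a universe $U$ with $|U|\le2^w$.

A *dictionary* consists of an initial memory, possibly random, and randomized programs for $\mathsf{insert}(x)$ and $\mathsf{member}(x)$. A *probe* is a read or write of one cell. All other computation is free, and only the memory persists between operations. During the first $n$ operations, with probability one, every operation terminates and every lookup answers correctly. Deletions will not be needed.

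A *white-box client* chooses each operation as a function of the current memory and the number of operations so far. A dictionary has *white-box cost* $c$ if, for every such client, $n$ operations make at most $cn$ probes in expectation. The client does not see future random choices. For a deterministic dictionary this is the usual amortized cost.

### 3.3 Layouts

The proofs use very little about insertions. A *history* is a finite sequence of keys.

A *layout* with *horizon* $m$ and *budget* $K$ assigns a memory $M(H)$ and a clock value $\tau(H)\in[0,K]$ to every history $H$ of length at most $m$. Whenever $H$ is a prefix of $H'$, the memories $M(H)$ and $M(H')$ must differ in at most $\tau(H')-\tau(H)$ cells.

We write $W(H)$ for the set of cells in which $M(H)$ differs from $M(\emptyset)$. Thus $|W(H)|\le K$.

## 4 The Lower Bounds

We state the results here and prove them in Section 6.

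**Theorem 4.1 (Main theorem).** Let $U=\{0,1\}^w$ and
$$X=\min\left\{\frac{\log n}{\log w},\ \frac{w}{\log s}\right\}.$$
Every dictionary has white-box cost $\Omega(\log X/\log\log X)$ as $X\to\infty$.

For $s=n^{O(1)}$ and fixed $\theta>0$, the bound is $\Omega(\log\log n/\log\log\log n)$ throughout the range
$$(\log n)^{1+\theta}\le w\le 2^{(\log n)^{1-\theta}}.$$

Theorem 4.1 follows from a trade-off in which insertions pay only for the cells they change, and lookups may err.

**Theorem 4.2 (Trade-off).** There is an absolute constant $\gamma$ with the following property. Let $U=\{0,1\}^w$, and let $t\ge2$ and $\lambda\ge1$ be integers. Consider a layout with horizon $n$ and budget $\lambda n$. Suppose a randomized procedure, given $x$ and $t$ reads of $M(H)$, decides whether $x$ occurs in $H$ with error at most $1/10$, for every $H$ and $x$. Then
$$\min\left\{\frac{\log n}{\log(w\lambda)},\ \frac{w}{\lambda\log s}\right\}\le t^{\gamma t}.$$

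For $w=O(\log n)$, a trie gives constant time in space $n^{1+\beta}$, for any fixed $\beta>0$. The last theorem shows that this space cannot be made linear.

**Theorem 4.3 (Short keys).** Fix $\theta>0$. Suppose $|U|\ge n^{1+\theta}$, $w=(\log n)^{O(1)}$ and $s\le n2^{\sqrt{\log n}}$. Every dictionary whose lookups use no fresh randomness has white-box cost $\Omega(\log\log\log n)$.

## 5 Case Studies

### 5.1 Specifications with Credits

Suppose a nonnegative potential $\Psi$ on memories starts at zero and satisfies
$$\mathbb E[\text{probes}+\Psi(M')]\le c+\Psi(M)$$
for every reachable memory $M$ and every operation, where $M'$ is the resulting memory. Summing over a run shows that the white-box cost is at most $c$. The lower bounds therefore apply to every analysis of this form.

The same holds for Tachis. We use its adequacy theorem [1]: if a Hoare triple for $e$ is provable from a precondition of $x$ credits, then the expected cost of $e$ is at most $x$. Write $\mathsf{cr}(x)$ for ownership of $x$ credits, and use the cost model that counts $\mathsf{tick}$ instructions.

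**Corollary 5.1.** Consider a correct, almost surely terminating dictionary for $w$-bit keys. Suppose it keeps its entire state in an array $\ell$ of $s$ words of $w$ bits, and executes $\mathsf{tick}\ 1$ at each access. Let $\mathit{Inv}(M,S)$ be any family of assertions, which may contain credits and ghost state. Suppose that:

1. Initialization establishes $\exists M.\ \ell\mapsto^*M*\mathit{Inv}(M,\emptyset)$ from $\mathsf{cr}(cn)$.
2. For every operation $o$, every $M$ and every $S$ with $|S|<n$, Tachis proves
$$\{\ell\mapsto^*M*\mathit{Inv}(M,S)*\mathsf{cr}(c)\}\ \ o\ \ \{\exists M'.\ \ell\mapsto^*M'*\mathit{Inv}(M',S')\},$$
where $S'$ is the set after $o$.

Then $c=\Omega(\log X/\log\log X)$.

*Proof.* A white-box client is a finite table. Implement it by a program that reads the array without ticking, selects the next operation from the table, and calls it. These reads preserve the points-to assertion and cost nothing. The load, frame and bind rules therefore give a triple for initialization followed by $n$ operations, from $\mathsf{cr}(2cn)$. By adequacy, the white-box cost is at most $2c$. Apply Theorem 4.1. ∎

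The corollary charges for all persistent state. It does not cover the idealized hash function of [1], which is itself implemented by a map whose accesses are free.

### 5.2 When Constant Cost Is Possible

**Corollary 5.2.** Fix $a>1$, and let $s=\lceil n^a\rceil$, $w=w(n)\ge\log s$ and $U=\{0,1\}^w$. Bounded white-box cost is achievable if and only if $\min\{\log n/\log w,\ w/\log n\}$ is bounded. When it is achievable, a deterministic dictionary achieves it.

*Proof.* Necessity is Theorem 4.1. If $w=O(\log n)$, a trie of degree about $n^{(a-1)/2}$ has constant depth and fits in $s$ cells for large $n$. If $\log n=O(\log w)$, use the deterministic linear-space structure of Pătraşcu and Thorup [8], which takes $O(1+\log n/\log w)$ time per operation. ∎

For $w=(\log n)^{O(1)}$, Andersson and Thorup [7] give a deterministic linear-space dictionary with time $O((\log\log n)^2/\log\log\log n)$ per operation. At $w=\log^2n$, the optimal white-box cost is therefore $(\log\log n)^{\Theta(1)}$, while hashing has constant expected cost against oblivious clients.

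## 6 Proofs of the Lower Bounds

### 6.1 From Dictionaries to Layouts

We first dispose of randomized insertions and self-adjusting lookups.

**Lemma 6.1.** Let $n\ge5$. A dictionary of white-box cost $c\ge1$ yields a layout with horizon $m=\lfloor n/2\rfloor$ and budget $5cm$. At each $M(H)$, every lookup correctly decides membership in $H$ using at most $8c$ probes in expectation.

*Proof.* Let $\Phi(M,k)$ be the largest expected cost that a white-box client can force in $k$ operations from $M$. Fix an initial memory $M_0$ of positive probability with $\Phi(M_0,n)\le cn$.

If an operation at $(M,k)$ has expected cost $g$, then $g+\mathbb E\Phi(M',k-1)\le\Phi(M,k)$. Hence some outcome of positive probability satisfies
$$\text{probes}+2\Phi(M',k-1)\le2\Phi(M,k)-g. \tag{1}$$
Fix one such outcome for each state and operation.

To *settle* a state, repeatedly execute a lookup of expected cost above $8c$, chosen by a fixed rule, until none remains. Define $M(H)$ by settling $M_0$, inserting the keys of $H$ in order, and settling after each insertion.

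By (1), $2\Phi$ never increases, and each settling lookup decreases it by more than $8c$. There are thus fewer than $n/4$ such lookups, so the limit of $n$ operations is never reached. Let $\tau(H)$ be the total decrease of $2\Phi$. Then $\tau(H)\le2cn\le5cm$, and by (1) increments of $\tau$ bound the number of changed cells. ∎

A lookup can be simulated without writing, by remembering its own writes. From now on, lookup procedures are distributions over decision trees that only read.

A layout may change many cells in a single step. The next lemma gets past such bursts by inserting extra keys.

**Lemma 6.2 (Padding).** Consider a layout with horizon $m$ and budget $K>0$. Let $0<\eta\le1$, and let $m'$ be an integer with $1\le m'\le\eta m/8$. Call $H$ *calm* if $|H|\le m-m'$ and every extension by at most $m'$ keys advances the clock by at most $(1+\eta)Km'/m$.

There is a prefix-preserving map $E\mapsto\widehat E$ from histories of length at most $\eta m/4$ to calm histories, such that $\widehat E$ contains every key of $E$.

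*Proof.* Insert the keys of $E$ in order. At the start and after each key, append extensions that violate the clock condition, chosen by a fixed rule, until none exists.

Each appended block has length at most $m'$ and advances the clock by more than $(1+\eta)Km'/m$. The blocks thus have total length at most $m/(1+\eta)\le m-\eta m/2$. Inductively, the history always has length at most $m-\eta m/4\le m-m'$. The process therefore stays within the horizon and ends in a calm history. ∎

The *padded layout* $E\mapsto M(\widehat E)$ has budget $K$ and horizon $\lfloor\eta m/4\rfloor\ge\eta m/8$. The extensions of a calm history also form a layout, with horizon $m'$ and budget $(1+\eta)Km'/m$.

### 6.2 Kernels and Schemes

A *kernel* $Z$ assigns a weight $Z(x,a)\ge0$ to every key $x$ and cell $a$. For a set of cells $T$, put $Z(x,T)=\sum_{a\in T}Z(x,a)$. The *mass* of $Z$ is the maximum over $x$ of the total weight. For a distribution $\mu$ on keys, put $\mu Z(T)=\mathbb E_{x\sim\mu}Z(x,T)$ and
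$$V(Z,\mu;D,\kappa)=\max_{\mathcal T}\ \mathbb E_{x\sim\mu}\max_{T\in\mathcal T}Z(x,T).$$
Here $\mathcal T$ ranges over families of at most $D$ sets, each containing at most $\kappa$ cells.

The quantity $V$ is monotone in $Z$, $D$ and $\kappa$. It is sublinear in $Z$ and convex in $\mu$. Note that $V(Z,\mu;1,K)=\max_{|W|\le K}\mu Z(W)$.

**Lemma 6.3 (Sampling).** Let $(\nu,Z)$ be a random pair of a distribution and a kernel of mass at most $t$, and let $\kappa\ge1$ be an integer. Suppose
$$\mathbb E[\nu Z(W)]\le a\quad\text{for every fixed }|W|\le K,\qquad\quad \mathbb E\,V(Z,\nu;1,\kappa)\le b.$$
For $N$ independent copies $(\nu_l,Z_l)$, except with probability $\exp(-2\varepsilon^2N/t^2)$,
$$\max_{|W|\le K}\frac1N\sum_l\nu_lZ_l(W)\le a+b+t\sqrt{\frac K{\kappa N}}+\varepsilon.$$

*Proof.* View $\nu_lZ_l$ as a vector indexed by cells, and obtain $q_l$ by setting its $\kappa$ largest entries to zero. The removed entries have expected sum at most $b$. Every entry of $q_l$ is at most $t/\kappa$, so $\|q_l\|_2^2\le t^2/\kappa$.

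Let $\bar q$ be the average of the $q_l$. By independence, $\mathbb E\|\bar q-\mathbb E\bar q\|_2^2\le t^2/(\kappa N)$. By Cauchy–Schwarz, every $W$ with $|W|\le K$ satisfies
$$\bar q(W)\le a+\sqrt K\,\|\bar q-\mathbb E\bar q\|_2.$$
The maximum in the statement therefore has expectation at most $a+b+t\sqrt{K/(\kappa N)}$. Changing one copy changes it by at most $t/N$, so the bounded differences inequality applies. ∎

Fix $t$ and $\lambda$ as in Theorem 4.2, and set
$$\varepsilon=\frac1{100t^3},\qquad I=\frac2\varepsilon,\qquad \alpha=6I+7,\qquad \lambda_j=\lambda\left(\frac{64}\varepsilon\right)^j,\qquad \kappa^*=\frac{\lambda_tt^2}{\varepsilon^2}.$$
Define two decreasing sequences of integers by
$$R_t=100w\kappa^*,\qquad R_j=R_{j+1}^{\alpha(I+1)},\qquad\qquad D_t=(s+1)^{\kappa^*},\qquad D_j=D_{j+1}^{I+1}.$$

**Definition 6.4.** A *stage-$j$ scheme*, for $0\le j\le t$, consists of:

- a distribution $\mu$ on $U$, and a layout with horizon $m\le n$ and budget $K$;
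- for each history $H$, an advice string $r(H)$ of $p\ge1$ bits, and a function $\varphi_H:U\to[0,1]$ that equals $1$ on the keys of $H$ and has sum at most $n$;
- for each advice string $r$ that occurs, a randomized procedure making $t-j$ probes, a function $e_r:U\to[0,1]$, and a kernel $Z_r$ of mass at most $j$.

These must satisfy three conditions.

**(S1)** For all $H$ and $x$, the procedure for $r=r(H)$, run on $M(H)$, satisfies
$$\bigl|\Pr[\text{accept }x]-\varphi_H(x)\bigr|\le e_r(x)+Z_r(x,W(H)).$$

**(S2)** For every $r$ that occurs,
$$\mathbb E_\mu e_r\le\tfrac1{10}+12j^3\varepsilon,\qquad V(Z_r,\mu;1,K)\le11j^2\varepsilon,\qquad V(Z_r,\mu;D_j,R_j)\le4j\varepsilon.$$

**(S3)** We have $m\ge R_jp$, $\ m\le K\le\lambda_jm$, and $\max_x\mu(x)\le2^{-w}(4nD_0)^j$.

The kernel $Z_r$ records the skipped probes. The function $\varphi_H$ allows for the extra keys that our constructions insert.

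### 6.3 Removing a Probe

**Lemma 6.5.** If $j<t$ and a stage-$j$ scheme exists, then a stage-$(j+1)$ scheme exists.

*Proof.* Write $Q=R_{j+1}$ and $D=D_{j+1}$. The numerical estimates below use $Q\ge100w\lambda_tt^2/\varepsilon^2$. For indices up to $I+1$, define
$$m_0=m,\qquad m_{i+1}=\lfloor m_i/Q^\alpha\rfloor,\qquad K_i=(1+\varepsilon)^i\,\frac Km\,m_i,\qquad \kappa_i=Q^{3i}.$$
Then $m_{I+1}\ge p$, $\ m_i\le K_i\le8\lambda_jm_i$, and $K_{i+1}\le2K_i/Q^\alpha$.

Let $P_r(x,\cdot)$ be the distribution of the first probe on input $x$ with advice $r$. For a distribution $\pi$ on advice strings, put $P_\pi=\mathbb E_{r\sim\pi}P_r$ and
$$F_i(\pi)=V(P_\pi,\mu;D^i,\kappa_i)+\mathbb E_{r\sim\pi}\bigl[1-V(P_r,\mu;1,K_i)\bigr]\ \in[0,2].$$

*Step 1: choosing a time scale.* We construct histories $H_0=\emptyset,H_1,\ldots$ such that the extensions of $H_i$ form a layout with horizon $m_i$ and budget $K_i$. Let $\mathcal R_i$ be the set of advice strings of these extensions, and let $v_i$ be the minimum of $F_i$ over distributions on $\mathcal R_i$.

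Apply Lemma 6.2 to this layout, with $\eta=\varepsilon$ and $m'=m_{i+1}$. We include the prefix $H_i$ in the notation $\widehat E$. Let $\mathcal R(E)\subseteq\mathcal R_i$ consist of the advice strings of the extensions of $\widehat E$ by at most $m_{i+1}$ keys.

If for some $E$ the minimum of $F_{i+1}$ over distributions on $\mathcal R(E)$ exceeds $v_i+\varepsilon$, set $H_{i+1}=\widehat E$ and continue. Since $v_i\in[0,2]$, the process stops at some $i\le I$. Fix this $i$. For every $E$, there is now a distribution $\pi_E$ on $\mathcal R(E)$ with $F_{i+1}(\pi_E)\le v_i+\varepsilon$.

Put $J=Q\kappa_{i+1}\le Q^{3I+4}$. We identify a tuple $\rho=(r_1,\ldots,r_J)\in\mathcal R_i^J$ with its empirical distribution, and call it *good* if
$$F_{i+1}(\rho)\le v_i+3\varepsilon. \tag{2}$$
Every $\mathcal R(E)^J$ contains a good tuple. To see this, draw $J$ independent samples from $\pi_E$. There are at most $2^{3w\kappa_{i+1}}$ pairs $(x,T)$ with $|T|\le\kappa_{i+1}$. By Hoeffding's inequality and a union bound, with positive probability $P_\rho(x,T)\le P_{\pi_E}(x,T)+\varepsilon$ holds for all these pairs, and the second term of $F_{i+1}$ also increases by at most $\varepsilon$.

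*Step 2: choosing clusters.* An *assignment* maps each key $x$ to a set $T(x)$ of at most $\kappa_i$ cells, and takes at most $D^i$ distinct values. The first term of $F_i$ is a maximum over assignments. By the minimax theorem, there is a random assignment $T$ such that
$$\mathbb E_T\,\mathbb E_{x\sim\mu}P_r(x,T(x))+1-V(P_r,\mu;1,K_i)\ge v_i\qquad\text{for all }r\in\mathcal R_i. \tag{3}$$
Draw $T$, and independently draw $x\sim\mu$. Let $C=T(x)$, and let $\nu$ be $\mu$ conditioned on $\{x':T(x')=C\}$. We call $(\nu,C)$ a random *cluster*. It satisfies $\mathbb E\nu=\mu$.

Let $\rho$ be good. Averaging (3) over $\rho$ and subtracting from (2) gives
$$\Bigl[V(P_\rho,\mu;D^{i+1},\kappa_{i+1})-\mathbb E\,\nu P_\rho(C)\Bigr]+\Bigl[\mathbb E_{r\sim\rho}\bigl(V(P_r,\mu;1,K_i)-V(P_r,\mu;1,K_{i+1})\bigr)\Bigr]\le3\varepsilon. \tag{4}$$
Both brackets are nonnegative, so each is at most $3\varepsilon$.

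*Step 3: bounding the skipped probes.* Let $B_r$ consist of the $\lfloor K_{i+1}\rfloor$ heaviest cells under $\mu P_r$, or of all cells if there are fewer. For any set of cells $C$, define a kernel of mass at most $j+1$ by
$$Z^{\rho,C}(x,a)=\mathbb E_{r\sim\rho}\bigl[Z_r(x,a)+P_r(x,a)\,\mathbf 1[a\notin C\cup B_r]\bigr].$$
Put $\kappa=\kappa_{i+1}-\kappa_i$, so that $Q\le\kappa\le R_j$. For good $\rho$ and a random cluster $(\nu,C)$, we claim that
$$\mathbb E\,V(Z^{\rho,C},\nu;D,\kappa)\le(4j+3)\varepsilon, \tag{5}$$
$$\mathbb E\,\nu Z^{\rho,C}(W)\le(11j^2+6)\varepsilon\qquad\text{for every fixed }|W|\le K_i. \tag{6}$$

For (5), treat the two summands of $Z^{\rho,C}$ separately. Fix $T$, choose an optimal family for each of its at most $D^i$ clusters, and combine these families. The result has at most $D^{i+1}\le D_j$ sets. By (S2), the first summand contributes at most $4j\varepsilon$.

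For the second summand, adjoin $C$ to every set in the family of the cluster $(\nu,C)$ before combining. The enlarged sets have size at most $\kappa_{i+1}$. Since the second summand vanishes on $C$, they capture, under $P_\rho$, its contribution plus $\nu P_\rho(C)$. Its contribution is therefore at most the first bracket of (4).

For (6), the first summand contributes at most $11j^2\varepsilon$, because $\mathbb E\nu=\mu$ and $K_i\le K$. The second contributes at most $\mathbb E_{r\sim\rho}\,\mu P_r(W\setminus B_r)$. The difference in the second bracket of (4) is the weight of the $\lfloor K_i\rfloor-\lfloor K_{i+1}\rfloor\ge|W|/2$ heaviest cells outside $B_r$. Twice this difference bounds $\mu P_r(W\setminus B_r)$, which proves (6).

*Step 4: restricting the keys.* Put $H^*=\widehat\emptyset$ and
$$f_\rho(x)=\min\bigl\{1,\ \mathbb E_{r\sim\rho}[e_r(x)+Z_r(x,W(H^*))]\bigr\}.$$
By (S2), $\mathbb E_\mu f_\rho\le\frac1{10}+(12j^3+11j^2)\varepsilon$.

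Draw $N=\lceil m_i/(\kappa_iQ^2)\rceil$ independent clusters $(\nu_l,C_l)$, and set
$$\mu'=\frac1N\sum_l\nu_l,\qquad C^*=\bigcup_lC_l,\qquad Z'_\rho=Z^{\rho,C^*}.$$
Our parameters give
$$QJp\le N\le n,\qquad\qquad t\sqrt{K_i/(\kappa N)}\le t\sqrt{16\lambda_j/Q}\le\varepsilon.$$
Observe that $Z'_\rho\le Z^{\rho,C_l}$ for every $l$. For a fixed good $\rho$, each of the following fails with probability at most $\exp(-2\varepsilon^2N/t^2)$:
$$\mathbb E_{\mu'}f_\rho\le\mathbb E_\mu f_\rho+\varepsilon, \tag{7}$$
$$V(Z'_\rho,\mu';D,Q)\le4(j+1)\varepsilon, \tag{8}$$
$$V(Z'_\rho,\mu';1,K_i)\le(11j^2+4j+11)\varepsilon\le11(j+1)^2\varepsilon. \tag{9}$$
Here (7) is Hoeffding's inequality. Inequality (8) follows from (5), convexity in the distribution, and Hoeffding's inequality. Inequality (9) is Lemma 6.3, applied with (5) and (6).

There are at most $2^{pJ}$ tuples. With probability above $1/2$, all three inequalities therefore hold for all good tuples.

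A random cluster conditions on a set of $\mu$-measure below $1/(4nD_0)$ with probability at most $D^i/(4nD_0)\le1/(4n)$. With probability at least $3/4$ no sampled cluster does so, and then $\mu'\le4nD_0\,\mu$ pointwise. Fix an outcome with all these properties.

*Step 5: the new scheme.* Use the distribution $\mu'$ and the padded layout $E\mapsto M(\widehat E)$. Its budget is $K_i$, and its horizon is $m'=\lfloor\varepsilon m_i/4\rfloor$. Let $W'(E)$ be the set of cells in which $M(\widehat E)$ differs from its initial memory $M(H^*)$.

For each $E$, choose extensions $H^1,\ldots,H^J$ of $\widehat E$, by at most $m_{i+1}$ keys each, whose advice strings form a good tuple $\rho$. Let $\Delta_h$ be the set of cells in which $M(H^h)$ differs from $M(\widehat E)$. By calmness, $|\Delta_h|\le K_{i+1}$. Hence $\Delta=\bigcup_h\Delta_h$ has size at most $JK_{i+1}\le K_i$.

The new advice consists of:

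- the tuple $\rho$;
- each set $\Delta_h$, with its contents in $M(H^h)$;
- the contents in $M(\widehat E)$ of $C^*$ and of each $B_{r_h}$.

Its length $p'$ satisfies
$$p'\le J(p+4wK_{i+1})+wN\kappa_i\le3wm_i/Q^2\le m'/Q.$$
Also $m'\le K_i\le(64\lambda_j/\varepsilon)m'$. Together with the bound on $\mu'$, this proves (S3).

The new procedure chooses $h$ uniformly and simulates the old procedure for $r_h$ on $M(H^h)$. It takes cells of $\Delta_h$ from the advice. If the first probe goes to $C^*\cup B_{r_h}\cup\Delta_h$, the advice supplies its answer. Otherwise the procedure guesses that the cell has its content in the fixed memory $M(H^*)$. In either case, the first probe is not made.

A guess can be wrong only for a cell in $W'(E)\setminus(C^*\cup B_{r_h})$. Moreover,
$$W(H^h)\subseteq W(H^*)\cup W'(E)\cup\Delta_h.$$
Thus (S1) holds with the kernel $Z'_\rho$ and
$$\varphi'_E=\frac1J\sum_h\varphi_{H^h},\qquad e'(x)=\min\{1,\ f_\rho(x)+Z'_\rho(x,\Delta)\}.$$
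Both $e'$ and $Z'_\rho$ are determined by the new advice. By (7) and (9),
$$\mathbb E_{\mu'}e'\le\tfrac1{10}+\bigl(12j^3+11j^2+1+11(j+1)^2\bigr)\varepsilon\le\tfrac1{10}+12(j+1)^3\varepsilon.$$
With (8) and (9), this proves (S2). ∎

### 6.4 The Last Stage

**Lemma 6.6.** In a stage-$t$ scheme, $n\max_x\mu(x)>1/4$.

*Proof.* No probes remain, so $g_r(x)=\Pr[\text{accept }x]+e_r(x)\in[0,2]$ depends only on $r$ and $x$. Applying (S1) to any history with advice $r$, and then (S2), gives
$$\mathbb E_\mu g_r\le n\max_x\mu(x)+\tfrac15+(24t^3+11t^2)\varepsilon.$$

Draw $x_1,\ldots,x_m$ independently from $\mu$. We apply Lemma 6.3 to the point masses at these keys, with kernel $Z_r$ and $\kappa=\kappa^*$. There are at most $D_t$ sets of at most $\kappa^*$ cells, and $\kappa^*\le R_t$. Hence (S2) allows $a=11t^2\varepsilon$ and $b=4t\varepsilon$. Also $t\sqrt{K/(\kappa^*m)}\le\varepsilon$.

Since $m\ge R_tp$, Lemma 6.3, Hoeffding's inequality and a union bound give a sequence such that, for every $r$ that occurs,
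$$\max_{|W|\le K}\frac1m\sum_lZ_r(x_l,W)\le(11t^2+4t+2)\varepsilon,\qquad\quad\frac1m\sum_lg_r(x_l)\le\mathbb E_\mu g_r+\varepsilon.$$

Let $H$ be this sequence, and let $r=r(H)$. Since $\varphi_H(x_l)=1$, condition (S1) gives $1\le g_r(x_l)+Z_r(x_l,W(H))$. Averaging over $l$,
$$1\le n\max_x\mu(x)+\tfrac15+53t^3\varepsilon=n\max_x\mu(x)+0.73.\qquad∎$$

*Proof of Theorem 4.2.* The definitions of the parameters give
$$\log R_0\le t^{O(t)}\log(w\lambda),\qquad\qquad\log D_0\le t^{O(t)}\lambda\log s.$$
If $n<R_0$, the first term of the minimum is $t^{O(t)}$.

Otherwise the given layout is a stage-$0$ scheme. Take $\mu$ uniform, one constant advice bit, $e=1/10$, $Z=0$, and $\varphi_H$ the indicator of $H$. Lemma 6.5 yields a stage-$t$ scheme. By Lemma 6.6 and (S3),
$$2^w<4n(4nD_0)^t.$$
Since $n\le s$, we obtain $w\le t^{O(t)}\lambda\log s$. ∎

*Proof of Theorem 4.1.* Round $c$ up to a positive integer, and apply Lemma 6.1. Stop each lookup after $t=80c$ probes. By Markov's inequality, the error is at most $1/10$. Theorem 4.2, with horizon $\lfloor n/2\rfloor$ and $\lambda=5c\le t$, gives $X\le t^{O(t)}$. Hence $c=\Omega(\log X/\log\log X)$. ∎

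### 6.5 Short Keys

In Step 4, restricting the keys can increase their probabilities by a factor of $4nD_0$. That is too much for a universe of size $n^{1+\theta}$. For deterministic lookups we can instead restrict on single cells, and lose a factor of only about $s/p$.

A *partial scheme with parameter $Y\ge1000w$*, where $Y$ is an integer, consists of:

- a distribution $\mu$, and a layout with horizon $m\le n$ and budget $Ym$;
- advice $r(H)$ of $p$ bits;
- for each $r$ that occurs, a set $G_r\subseteq U$ with $\mu(G_r)\ge\delta:=1/Y$, and a deterministic procedure for inputs in $G_r$.

On $M(H)$, the procedure must accept every key of $H$ in $G_{r(H)}$, and must accept at most $y$ inputs altogether. Put $\zeta=y\max_x\mu(x)$.

Define $d_0=2$ and $d_t=13d_{t-1}^2$. A partial scheme making $t$ probes is *long* if $m\ge Y^{d_t}p$.

**Lemma 6.7.** Suppose a long partial scheme makes $t\ge1$ probes, and $s/p\le\Gamma$. Then there is a long partial scheme making $t-1$ probes, with $p'\ge p$ and $\zeta'\le2\Gamma\zeta$.

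*Proof.* Write $d=d_{t-1}$, $\ k=Y^{2d+5}$ and $m_1=pY^{2d^2+9d+8}$. Since $d\ge2$, we have $m\ge m_1Y^{4d+8}$. Also $Y^{d_t}\le\Gamma$. Pad the layout using Lemma 6.2, with $\eta=1$ and $m'=m_1$.

Let $A_r(x)$ be the first cell probed for $x\in G_r$. For each padded history, greedily build a list $r_1,r_2,\ldots$ from the advice strings of its extensions by at most $m_1$ keys. Write
$$L(x)=\{A_{r_h}(x):x\in G_{r_h}\}$$
for the current list. Append $r$ if $\mu\{x\in G_r:A_r(x)\notin L(x)\}\ge\delta/2$. Stop when no such $r$ exists or the list has length $k$.

*Case 1: every list reaches length $k$.* Then $\mathbb E_\mu|L(x)|\ge k\delta/2$ and $|L(x)|\le k$. So $|L(x)|\ge k\delta/4$ on a set of measure at least $\delta/4$.

Sample cells pairwise independently, with a probability $q\in[4/(k\delta),8/(k\delta))$ that is a power of two. An affine map over $\mathbb F_{2^w}$ does this with a seed of $2w$ bits. Let $G'$ be the set of $x$ for which $L(x)$ contains a sampled cell.

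By the second moment inequality, each $x$ with $|L(x)|\ge k\delta/4$ belongs to $G'$ with probability at least $1/2$. Thus $\mathbb E\mu(G')\ge\delta/8$, and $\mu(G')\ge\delta/16$ with probability at least $\delta/16$. By Markov's inequality, some seed achieves this while sampling at most $32qYm/\delta\le256Y^3m/k$ changed cells of the padded layout.

The new advice contains this seed, the sampled changed cells with their contents, the list, and the changes made by each listed extension. Its length is at most
$$1000wY^3m/k+k(p+6wYm_1)\le2m/Y^{2d+1}.$$
For $x\in G'$, simulate the lookup in a listed extension whose first probe for $x$ is sampled. The advice and the initial memory determine the content of that cell, so the probe is unnecessary.

The new horizon is at least $m/8$. With $Y'=Y^2$, the resulting scheme is long, and $\zeta'\le k\zeta\le\Gamma\zeta$.

*Case 2: some list stops earlier.* Restrict to the extensions of that padded history. They form a layout with horizon $m_1$ and budget $2Ym_1$. Every advice string in this layout satisfies
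$$\mu\{x\in G_r:A_r(x)\in L(x)\}\ge\delta/2.$$

Put $U_a=\{x:a\in L(x)\}$, and discard the cells with $\mu(U_a)<\delta/(4s)$. The sum $\sigma$ of $\mu(U_a)$ over the remaining cells lies in $[\delta/4,k]$. Draw $N=Y^2kp$ cells independently, with probabilities $\mu(U_a)/\sigma$. Let $\mu'$ be the average of the distributions $\mu(\cdot\mid U_a)$ over the drawn cells, and let
$$G'_r=\{x\in G_r:A_r(x)\text{ was drawn}\}.$$

For one drawn cell $a$, the conditional measure $\mu(\{x\in G_r:A_r(x)=a\}\mid U_a)$ has expectation at least $\delta/(4k)$. By the first Chernoff bound, $\mu'(G'_r)\ge\delta/(8k)$ for all $r$, except with probability $2^p\exp(-Yp/32)<1/4$.

For each $x$ in the support of $\mu$, the ratio $\mu'(x)/\mu(x)$ is an average of $N$ independent variables in $[0,4s/\delta]$, with mean at most $4k/\delta$. By the second Chernoff bound and a union bound over $x$, with probability at least $3/4$ all these ratios are at most
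$$24kY+4(w+2)sY/N\le2\Gamma.$$

Fix an outcome with both properties. Append the contents of the drawn cells to the advice, which makes the first probe unnecessary on $G'_r$. Then $p'\le p+wN\le pY^{2d+8}$. With $Y'=Y^{2d+7}$, we have $m_1\ge(Y')^dp'$, so the new scheme is long. ∎

*Proof of Theorem 4.3.* Suppose the white-box cost is at most an integer $c\ge1$, with $t=8c\le\frac12\log\log\log n$. Lemma 6.1 gives a partial scheme making $t$ probes. Take $\mu$ uniform, $G_r=U$, $\ Y=1000w+5c$, and constant advice of length $p=\lfloor n/2^{\sqrt{\log n}}\rfloor$. Then $\zeta\le n^{-\theta}$.

Since $13d_t=26^{2^t}$, the scheme is long for large $n$. Put $\Gamma=s/p=2^{O(\sqrt{\log n})}$. Applying Lemma 6.7 $t$ times gives a long scheme with no probes, for which
$$\zeta\le(2\Gamma)^tn^{-\theta}\le\frac1{2\Gamma}\le\frac\delta2.$$

In this final scheme, each advice string $r$ rejects a subset of $G_r$ of measure at least $\delta/2$. A sequence of $m\ge Y^2p$ independent keys from $\mu$ misses this subset with probability at most $\exp(-Yp/2)<2^{-p}$. Some history therefore meets the rejected set of every advice string, including its own. One of its keys is then rejected, a contradiction. ∎

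## 7 Related and Future Work

### 7.1 Related Work

**Lower bounds for dictionaries.** Dietzfelbinger et al. [4] prove an $\Omega(\log n)$ amortized bound for a class of deterministic hashing schemes. Sundar [5] proves a superconstant bound in a more general multilevel hashing model.

The closest earlier work is Sundar's unpublished manuscript. According to Pagh [6], it states an amortized cell-probe bound of $\Omega(\log\log_wn/\log\log\log_wn)$ for deterministic dictionaries. We have not seen the manuscript, and we claim no priority for that deterministic statement. Theorem 4.1 covers arbitrary randomized operations, and Theorem 4.2 permits lookup errors. Theorem 4.3 covers key lengths at which constant time is possible in polynomial space.

**Upper bounds.** Besides [7, 8], Pagh [6] gives deterministic lookups in $(\log\log n)^{O(1)}$ time with polylogarithmic update time. Östlin and Pagh [9] use expanders to answer a randomized lookup in one probe with high probability, at the price of storing each key in many cells. Their construction explains why Theorem 4.2 must involve the ratio of $w$ to $\lambda$.

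**Proof techniques.** Eliminating probes one at a time goes back to Ajtai [10] and Miltersen et al. [11]. Our advice plays the role of the published bits of Pătraşcu and Thorup [12]. Geometrically decreasing time scales come from Fredman and Saks [13]. The cell sampling in Case 1 of Lemma 6.7 follows ideas of Katz and Trevisan [14] and Panigrahy, Talwar and Wieder [15]. We add the minimax choice between spreading and clustering, and the invariant (S2) for skipped probes.

**Adaptive and oblivious clients.** The term white-box comes from work on data streams [17]. The selection of outcomes in Lemma 6.1 resembles the derandomization of online algorithms by Ben-David et al. [16]. It does not derandomize lookups, since finding a good outcome could require reading the whole memory. Elton [18] and Oblivious Probabilistic Outcome Logic [19] reason about adversaries with restricted information. Our results show that some such restriction is necessary for a constant-cost dictionary specification at all word sizes.

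### 7.2 Future Work

**The exact cost.** For $w=\log^2n$, the upper and lower bounds still differ by a factor of $\log\log n$. For longer words the gap is larger.

**Short keys and randomized lookups.** We have not extended Theorem 4.3 to randomized lookups, and we have no reason to think its bound is tight.

**Mechanization.** The proofs here, including Corollary 5.1, have not been checked in a proof assistant.

## 8 Conclusion

We proved that dictionaries require superconstant amortized expected cost against clients that see their memory, for every word size at which tries and fusion trees do not already give constant time. The bound places no restriction on the representation or on the use of randomness. It applies to every potential argument that holds state by state, including per-operation credit specifications in Tachis.
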